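\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title{Subgroup growth of finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $s_n(G)$ be the number of subgroups of index at most $n$ in a group $G$.
We construct a finitely presented group with
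$$\log s_n(G) \asymp \Big(\frac{\log n}{\log\log n}\Big)^2,$$
so Lubotzky's gap theorem for linear groups does not extend to finitely presented groups.
We also realize all efficiently computable growth types from $n^{\log n}$ to $2^{n^{1/2-\epsilon}}$.
Nevertheless, a gap exists: if $G$ is finitely presented and
$$\lim_{n \to \infty} \frac{\log s_n(G)}{\log n \, \log\log n} = 0,$$
then $s_n(G)$ is bounded by a polynomial.
The classification of finite simple groups is used.
\end{abstract}

\maketitle

\section{Introduction}

The subgroup growth of a finitely generated group $G$ is the function
\begin{equation}
s_n(G) := |\{H \leq G : [G:H] \leq n\}|.
\end{equation}
Following \cite{LS}, we say that $G$ has growth type $f$ if, for some $a,b>0$,
we have $s_n(G) \leq f(n)^a$ for all large $n$ and $s_n(G) \geq f(n)^b$ for infinitely many $n$.
The type is strict if the second inequality holds for all large $n$.
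Lubotzky, Mann and Segal \cite{LMS} characterized the groups of polynomial subgroup growth,
and Lubotzky \cite{L} found a gap: a linear group whose growth is not polynomial has growth type at least $n^{\log n/\log\log n}$.
No such gap exists among all finitely generated groups.
The type $n^{\log n/(\log\log n)^2}$ was obtained in \cite{LPS},
Segal \cite{Se} obtained arbitrarily slow non-polynomial growth,
and Pyber \cite{P2} filled the range from $n^{\log n}$ to $n^n$ (see also \cite{KN}).
These constructions do not give finite presentations,
and the growth spectrum of finitely presented groups is among the open problems of \cite{LS}.
In particular, does Lubotzky's gap hold for finitely presented groups?
If it does not, can they grow as slowly as Segal's groups?
We answer both questions in the negative.

\begin{thm} \label{Res}
\leavevmode
\begin{enumerate}
\item There is a finitely presented group of strict growth type
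$$n^{\log n/(\log\log n)^2}.$$
\item Let $g \colon \mathbb{N} \to \mathbb{N}$ be nondecreasing and computable in time polynomial in the number of digits of its argument.
Assume that for some $\alpha < 1/2$ and all large $n$,
\begin{equation} \label{RangeEq}
\log n \leq g(n) \leq n^{\alpha}.
\end{equation}
Then there is a finitely presented group of growth type $n^{g(n)}$.
\end{enumerate}
\end{thm}

As far as we know, no finitely presented group was known to lie inside Lubotzky's gap.
The familiar intermediate types for finitely presented groups are $n^{\log n/\log\log n}$ and $n^{\log n}$,
which come from arithmetic groups (see \cite{L,LS}),
and the types $2^{n^{1/d}}$ of the metabelian groups in \cite{SS}.
Part $(2)$ gives, for instance, $2^{n^{\theta}}$ for every algebraic $\theta \in (0,1/2)$.

As in \cite{KN,LPS,P2}, our groups have many alternating quotients.
The difficulty is to exclude all other finite quotients by finitely many relations.
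For this we take up the method by which Nikolov, Shemtov and Shusterman \cite{NSS} showed that gradients vanish in direct products.
They generate a subdirect product by a diagonal copy of a generating set together with a few \emph{normal} generators,
and they control the central discrepancy by a Schur multiplier.
We apply these two observations to relations:
one commutation relation, conjugated by a diagonal subgroup, makes an entire direct factor commute (Propositions \ref{DiagProp} and \ref{PairProp}).
The groups we obtain resemble the alternating full groups of \cite{GM,Ne}.
Related devices shorten presentations of simple groups in \cite{GKKL} and of direct powers in \cite{Br},
and finite quotients of finitely presented groups are made to depend on computations in \cite{BELS,BW}.

Our second result shows that finite presentability does restrict the growth.

\begin{thm} \label{SecRes}
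Let $G$ be a finitely presented group whose subgroup growth is not polynomial.
Then there is $c>0$ such that
\begin{equation}
s_n(G) \geq n^{c \log\log n}
\end{equation}
for infinitely many $n$.
\end{thm}

Since there are only countably many finitely presented groups, some gap has to exist, but countability gives no explicit bound.
By Theorem \ref{SecRes}, no finitely presented group has the same finite quotients as one of the slowest groups in \cite{Se}.
The proof follows the outline of \cite{LMS,MS}.
The additional ingredient is a nonlinear version of a fact that is also used in \cite{NSS}:
in a finitely presented group, the torsion in the abelianization of a subgroup is at most exponential in the index.

The two theorems do not determine the whole spectrum.
We do not know where between $n^{\log\log n}$ and $n^{\log n/(\log\log n)^2}$ the gap ends,
nor which types occur above $2^{\sqrt{n}}$.
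We also make no claim that the groups in Theorem \ref{Res} are residually finite.

\section{Preliminaries}

For a finite set $\Omega$ with $|\Omega| \geq 8$, let $\tA(\Omega)$ be the nonsplit double cover of $\Alt(\Omega)$.
By a theorem of Schur, this is the universal central extension.
Hence a homomorphism from a finite direct power of $\tA(\Omega)$ to $H/Z$, where $Z$ is central in $H$, lifts uniquely to $H$.
By a $3$-cycle in $\tA(\Omega)$ we mean the lift of order $3$ of a $3$-cycle.
For $J \subseteq \Omega$, let $\tA(J)$ be generated by the $3$-cycles supported in $J$.
This subgroup is the full preimage of $\Alt(J)$ if $|J| \geq 4$, and is perfect if $|J| \geq 5$.
Disjoint subsets give commuting subgroups.

\begin{prop} \label{GlueProp}
Let $\Omega = \{1,\dots,d\}$ with $d \geq 8$, and set $c_i := (i,i+1,i+2)$.
For every interval $J$ of $8$ points, let $\varphi_J \colon \tA(J) \to \Gamma$ be a homomorphism.
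Assume that these agree on the intersection of any two consecutive intervals,
and that the images of $c_i$ and $c_j$ commute whenever $|i-j| \geq 3$.
Then the $\varphi_J$ extend to a homomorphism $\tA(\Omega) \to \Gamma$.
\end{prop}

\begin{proof}
The image $z$ of the central involution does not depend on $J$, so it is central in the group $H$ generated by the images of the $\varphi_J$.
By \cite{VV}, the group $\Alt(\Omega)$ is presented on the $c_i$ by the relations $[c_i,c_j]=1$ for $|i-j| \geq 3$,
together with relations involving at most three consecutive generators each.
All of these hold in $H/\langle z \rangle$.
The lift $\tA(\Omega) \to H$ of the resulting homomorphism agrees with each $\varphi_J$, by uniqueness of lifts.
\end{proof}

Put $I := \{1,\dots,16\}$, $S := \tA(I)$ and $S_J := \tA(J)$ for $J \subseteq I$.
For a subset $U$ of a finite set $B$, let $\delta_U \colon S \to S^B$ be the diagonal map into the coordinates in $U$.

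\begin{defi}
Let $\Gamma$ be a group with a distinguished homomorphism $\one \colon S \to \Gamma$.
Homomorphisms $e_1,\dots,e_s \colon S \to \Gamma$ are \emph{compatible} if there are a finite set $B$, subsets $U_i \subseteq B$,
and a homomorphism $\Phi \colon S^B \to \Gamma$ with $\Phi\delta_B = \one$ and $\Phi\delta_{U_i} = e_i$.
A \emph{part} is a member of a compatible family.
\end{defi}

Let $U$ be a Boolean combination of the $U_i$, let $|J| \geq 5$, and let $\sigma \in S_J$.
Since $S_J$ is perfect, the identities
\begin{equation} \label{BoolEq}
[\delta_U(\sigma),\delta_V(\tau)] = \delta_{U \cap V}([\sigma,\tau]), \quad
\delta_{B \setminus U}(\sigma) = \delta_U(\sigma)^{-1}\delta_B(\sigma)
\end{equation}
express $\Phi\delta_U(\sigma)$ as a word in elements of $\one(S_J)$ and of the $e_i(S_J)$.
The word depends only on $\sigma$ and on the Boolean expression.
Thus $e \wedge f$, $\neg e$ and the relation $e \leq f$ are well defined for compatible parts.
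Once the coordinates killed by $\Phi$ are deleted, the map $U \mapsto \Phi\delta_U$ is injective,
so a compatible family generates a finite Boolean algebra, whose zero is the trivial homomorphism.
If $e \wedge f = 0$, then $e(S)$ and $f(S)$ commute.
We may always take $B = \{0,1\}^s$ and $U_i = \{\beta : \beta_i = 1\}$,
and then $S_J^B$ is generated by $\delta_B(S_J)$ and the $\delta_{U_i}(S_J)$.

The following is the form in which we use the proof of \cite[Theorem 3.1 (3)]{NSS}.

\begin{prop} \label{DiagProp}
Let $e \leq f$ be compatible parts, and let $c \in S$ be a $3$-cycle.
An element of $\Gamma$ that commutes with $f(S)$ and with $e(c)$ commutes with $e(S)$.
\end{prop}

\begin{proof}
We have $f(\sigma)e(c)f(\sigma)^{-1} = e(\sigma c \sigma^{-1})$, and $c$ normally generates $S$.
Hence $e(S) \leq \langle f(S), e(c) \rangle$.
\end{proof}

\begin{prop} \label{PairProp}
A finite family of pairwise compatible parts is compatible.
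\end{prop}

\begin{proof}
By induction, assume that $e_1,\dots,e_s$ are compatible by means of $\Phi \colon S^B \to \Gamma$, with $B = \{0,1\}^s$,
and that $f$ is compatible with each $e_i$.
Set $e_0 := \one$ and $U_0 := B$.
For $J \subseteq I$, let $\Gamma_J$ be generated by $f(S_J)$ and all the $e_i(S_J)$.
By pairwise compatibility, $\Gamma_J$ and $\Gamma_K$ commute if $J$ and $K$ are disjoint.

Let $|J| = 8$, let $K := I \setminus J$, and let $\tau \in S$ take $J$ to $K$.
For $\sigma \in S_J$,
\begin{equation}
f(\tau)e_i(\sigma)f(\tau)^{-1} = (e_i \wedge \neg f)(\sigma) \cdot (e_i \wedge f)(\tau\sigma\tau^{-1})
\stackrel{\ref{BoolEq}}{\in} \Gamma_J\Gamma_K.
\end{equation}
So the conjugate of $\Phi$ by $f(\tau)$ maps $S_J^B$ into $\Gamma_J\Gamma_K$, which is a central quotient of $\Gamma_J \times \Gamma_K$.
Lifting, and projecting to the first factor, we get $\Phi_0 \colon S_J^B \to \Gamma_J$.
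By uniqueness of lifts, $\Phi_0\delta_{U_i} = e_i \wedge \neg f$ on $S_J$.
Exchanging $f$ and $\neg f$ gives $\Phi_1 \colon S_J^B \to \Gamma_J$ with $\Phi_1\delta_{U_i} = e_i \wedge f$ on $S_J$.
The image of $\Phi_0$ commutes with $f(S)$ and with each $(e_i \wedge f)(S_K)$,
so by Proposition \ref{DiagProp} it commutes with the image of $\Phi_1$.
We thus have a homomorphism
$$\Phi_J \colon S_J^{B \times \{0,1\}} \to \Gamma$$
that restricts to $f$ and to the $e_i$ on the appropriate diagonal copies of $S_J$.

By \eqref{BoolEq}, the maps $\Phi_J$ and $\Phi_{J'}$ agree over $J \cap J'$ whenever $|J \cap J'| \geq 5$.
Changing $J$ one point at a time, we see that the image of a $3$-cycle placed in a given coordinate is independent of $J$.
Any two $3$-cycles are supported in a common $J$.
Hence Proposition \ref{GlueProp} applies in each coordinate, and the resulting homomorphisms $S \to \Gamma$ have commuting images.
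Their product is the required map, as can be checked on $3$-cycles.
\end{proof}

For Theorem \ref{SecRes} we need to move solutions of polynomial equations from one characteristic to another.
Statements of this kind are well known (see, for instance, \cite{Ko}),
but we need to keep track of two different degrees.
The norm of a polynomial is the sum of the absolute values of its coefficients.

\begin{prop} \label{TransferProp}
Let $Y \subseteq \mathbb{A}^n_{\Z}$ be of dimension at most $\delta$, and defined by polynomials of degree at most $D_1$.
Let $X \subseteq Y$ be defined by further polynomials of degree at most $D_2$, and let $f$ be one more polynomial of degree at most $D_2$.
Assume that all these polynomials have norm at most $e^{\eta}$, where $\eta \geq 1$, and set
\begin{equation}
\beta := (n^2+\eta)(D_1+1)^{n+1}(D_2+2)^{\delta+1}.
\end{equation}
Let $y \in X(\Fb_p)$, where $f(y) \neq 0$ and $\log p > \beta$. Then:
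\begin{enumerate}
\item $y$ is a specialization of a point of $X$ over a finitely generated domain of characteristic $0$;
\item there are a prime $p_0 = O(\beta)$ and a point $y_0 \in X(\Fb_{p_0})$ with $f(y_0) \neq 0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $h$ be the Faltings height of cycles on $\mathbb{P}^n_{\Z}$, for the Fubini--Study metric.
By \cite[\S\S 3.2--3.3]{BGS}, it is additive, it is nonnegative on effective cycles, and $h(\mathbb{P}^n_{\Z}) \leq n^2$.
An integral subscheme of the fibre over a prime $q$ has height at least $\log q$.
Moreover, if a form $F$ of degree $D$ and norm at most $e^\eta$ does not vanish on an integral subscheme $Z$, then
$$h(\mathrm{div}\, F|_Z) \leq D\,h(Z) + \eta \deg Z_{\mathbb{Q}}.$$
Setting $\|Z\| := h(Z) + \eta \deg Z_{\mathbb{Q}}$ and using B\'ezout's theorem, we get
\begin{equation} \label{CutEq}
\|\mathrm{div}\, F|_Z\| \leq (D+1)\|Z\|.
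\end{equation}

Start with $Z = \mathbb{P}^n_{\Z}$.
As long as some homogenized equation $F$ of $Y$ does not vanish on $Z$,
replace $Z$ by a component of $\mathrm{div}\, F|_Z$ containing $y$.
This stops after at most $n+1$ steps, and then $\dim Z \leq \delta$.
Continue with the equations of $X$, for at most $\delta$ steps.
We arrive at an integral $Z$ with $y \in Z \cap \mathbb{A}^n \subseteq X$, and \eqref{CutEq} gives $(D_2+2)\|Z\| \leq \beta$.
As $\log p > \beta$, the scheme $Z$ is not contained in the fibre over $p$.
The coordinate ring of $Z \cap \mathbb{A}^n$ is therefore as required in $(1)$.

Being proper and dominant over $\Z$, the scheme $Z$ meets every fibre.
Let $F$ be the homogenization of $f$, multiplied by the equation of the hyperplane at infinity.
If $F$ vanishes on the fibre of $Z$ over $q$, then $\mathrm{div}\, F|_Z$ has a component over $q$.
By \eqref{CutEq}, the sum of $\log q$ over all such primes is at most $\beta$.
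Chebyshev's estimate now gives $(2)$.
\end{proof}

\section{Upper bounds on the number of relations}

We show that finitely many relations suffice to confine the finite quotients of a group to a prescribed product of alternating groups and their covers.

\begin{defi}
A \emph{system} consists of a finite alphabet $\Sigma$ and subsets $\Sigma_0 \subseteq \Sigma$, $\mathcal{F} \subseteq \Sigma^5$.
A \emph{solution of length $n$}, where $n$ is coprime to $6$, is a map $\omega \colon \Z/n\Z \to \Sigma$
with $\omega^{-1}(\Sigma_0) = \{0\}$ such that for all $x,y$,
\begin{equation} \label{SolEq}
\big(\omega(x-1),\omega(x),\omega(x+1),\omega(y),\omega(x+y)\big) \notin \mathcal{F}.
\end{equation}
We put $\Omega_\omega := (\Z/n\Z)^2 \times I$.
\end{defi}

\begin{thm} \label{TechThm}
For every system there is a finitely presented group $G$ such that:
\begin{enumerate}
\item every finite quotient of $G$ is a quotient of $\prod_{\omega \in \mathcal{W}} \tA(\Omega_\omega)$ for some finite set $\mathcal{W}$ of solutions;
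\item $G$ maps onto $\prod_{\omega \in \mathcal{W}} \Alt(\Omega_\omega)$ for every finite set $\mathcal{W}$ of solutions.
\end{enumerate}
\end{thm}

\begin{proof}
Attach a parity to each letter.
By enlarging $\mathcal{F}$, require that $\omega(0)$ be even, and that $\omega(x)$ and $\omega(x+1)$ have different parities unless $\omega(x+1) \in \Sigma_0$.
Every solution admits exactly one such decoration, so we may assume that our system is of this form.

\emph{The presentation.}
The group $\Lambda_0 := \SL_2(\Z[1/6])$ is finitely presented \cite{BS} and perfect.
It is generated by $\SL_2(\Z)$ and the matrices $t_p := \mathrm{diag}(p,p^{-1})$ for $p=2,3$.
Let $\Lambda$ be the amalgam of $\Z^2 \rtimes \SL_2(\Z)$ and $\Lambda_0$ over $\SL_2(\Z)$, modulo the relations
\begin{equation} \label{LamEq}
t_p(1,0)t_p^{-1} = (p,0), \quad t_p^{-1}(0,1)t_p = (0,p) \qquad (p=2,3).
\end{equation}
Then $\Lambda$ is finitely presented and perfect, and it acts by affine maps on $(\Z/n\Z)^2$ for every $n$ coprime to $6$.
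By \eqref{LamEq}, the image of $\Z^2$ in a finite quotient of $\Lambda$ has order coprime to $6$ and is normal.

Set $W := \Lambda^I \rtimes \Alt(I)$, write $\Lambda^{(i)}$ for the $i$-th factor of $\Lambda^I$,
and let $\one \colon S \to \Alt(I) \leq W$ be the natural map.
For $\lambda \in \Lambda$ and a part $e$, let $\lambda e$ be the conjugate of $e$ by $(\lambda,\dots,\lambda)$.
This operation fixes $\one$, so it preserves compatibility and the Boolean operations.

Let $B \subseteq \Sigma^6$ be the set of all tuples
$$\big(\omega(x-1),\omega(x),\omega(x+1),\omega(y),\omega(y+1),\omega(x+y)\big)$$
that occur in solutions.
For each of the six arguments $\psi$ and each $s \in \Sigma$, let $[\psi:s]$ be $\delta_U$,
where $U$ is the set of tuples whose entry at $\psi$ is $s$.
We use the same notation with a set of letters in place of $s$, and put
$$o := [x:\Sigma_0] \wedge [y:\Sigma_0].$$
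Below, $\phi$ always denotes one of the linear forms $x,y,x+y$ on $\Z^2$.
Let $G$ be the quotient of $W * S^B$ by the following relations.
\begin{enumerate}
\item[(R1)] $\delta_B = \one$.
\item[(R2)] $\ker \phi$ fixes $[\phi:s]$.
For $j \in \Z$ we may then define $[\phi+j:s] := (-v)[\phi:s]$, where $\phi(v) = j$.
For $x-1$, $x+1$ and $y+1$, this part equals the one defined above.
\item[(R3)] $[\phi:s](c)$ commutes with $\Lambda^{(i)}$ whenever the $3$-cycle $c$ fixes $i$.
\item[(R4)] $o(S)$ commutes with $\Lambda_0^I$.
\end{enumerate}
These amount to finitely many relations.
By \eqref{BoolEq} and (R2), the group $G$ is generated by $W$ and the $[\phi:s](S)$.
The property in (R3) passes to translates.
It also passes to Boolean combinations, by \eqref{BoolEq} applied to a set of five points that contains the support of $c$ and omits $i$.
So it holds for all the parts that appear below.

Let $\Gamma$ be a finite quotient of $G$.
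We now regard all parts as homomorphisms to $\Gamma$, so that there are only finitely many of them.

\emph{The solutions.}
Any two of $x,y,x+y$ form a basis of the dual of $\Z^2$.
Hence, for $\phi \neq \phi'$ and any $i,j$, the parts $[\phi+i:s]$ and $[\phi'+j:s]$, with $s \in \Sigma$, form a translate of a compatible family.
The definition of $B$ gives
\begin{equation} \label{AxisEq}
\begin{split}
[y:\Sigma_0] \wedge [x+j:s] &= [y:\Sigma_0] \wedge [x+y+j:s], \\
[x:\Sigma_0] \wedge [y+j:s] &= [x:\Sigma_0] \wedge [x+y+j:s]
\end{split}
\end{equation}
for $j=0$, and translation gives these identities for all $j$.
In particular, $o$ is the meet of any two of the three parts $[\phi:\Sigma_0]$.
Using the two forms other than $\phi$, we deduce from Proposition \ref{PairProp} that $o$ is compatible with every $[\phi+j:s]$, and that
\begin{equation}
o_{j,s} := o \wedge [x+j:s] \stackrel{\ref{AxisEq}}{=} o \wedge [x+y+j:s] \stackrel{\ref{AxisEq}}{=} o \wedge [y+j:s].
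\end{equation}
As we are free to choose the form, the same proposition shows that the $o_{j,s}$ are compatible with one another and with every $[\phi+i:s']$.
So they generate a Boolean algebra $\mathcal{A}$,
which remains compatible when any compatible family of parts $[\phi+i:s']$ is adjoined.

Let $a \leq o$ be an atom of $\mathcal{A}$.
For each $j \in \Z$ there is a unique letter $\omega(j)$ with $a \leq o_{j,\omega(j)}$, and the map $\omega$ determines $a$.
For all $v \in \Z^2$, all $\phi$ and all $j$,
\begin{equation} \label{AtomEq}
va \leq [\phi+j : \omega(\phi(v)+j)].
\end{equation}
Since $va \neq 0$ and no tuple of $\mathcal{F}$ occurs in $B$, the map $\omega$ satisfies \eqref{SolEq}.
Clearly $\omega(0) \in \Sigma_0$.

Let $\Lambda_a$ be the group of those $\lambda \in \Lambda$ whose copies in all the $\Lambda^{(i)}$ commute with $a(S)$.
By (R3), (R4) and Proposition \ref{DiagProp}, we have $\Lambda_0 \leq \Lambda_a$.
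It follows that $\Lambda_a \cap \Z^2 = n\Z^2$ for some $n$ coprime to $6$, and that
$$X := \Lambda/\Lambda_a \cong (\Z/n\Z)^2.$$
By \eqref{AtomEq}, the map $\omega$ has period $n$.
Suppose that $\omega(j) \in \Sigma_0$, and let $v := (j,0)$.
Then $va \leq o$, so Proposition \ref{DiagProp} also gives $\Lambda_0 \leq v\Lambda_a v^{-1}$.
Thus $\Lambda_a$ contains $\SL_2(\Z)$ and its conjugate by $v^{-1}$, so it contains $(0,j)$, and $n$ divides $j$.
We conclude that $\omega$ is a solution of length $n$.

For $x = \lambda\Lambda_a \in X$, set $a_x := \lambda a$. We claim that
\begin{equation} \label{OrthEq}
[a_x(S),a_{x'}(S)] = 1 \quad \text{for } x \neq x'.
\end{equation}
After translating, we have to compare $a$ with $va$ for $v \in \Z^2 \setminus n\Z^2$.
By \eqref{AtomEq}, $va \wedge o = 0$.
If $c$ and $c'$ are disjoint $3$-cycles, then $(va)(c')$ commutes with $a(c)$ by (R3).
Proposition \ref{DiagProp}, applied to $a \leq o$, gives \eqref{OrthEq}.

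\emph{The alternating groups.}
Call the sets $X \times \{i\}$ the sheets of $\Omega_\omega = X \times I$.
A transversal is a set with one point $(\lambda_i\Lambda_a,i)$ in each sheet.
It determines a homomorphism $S \to \Gamma$, namely the conjugate of $a$ by $(\lambda_i)_{i \in I}$.
By (R3), the value of this homomorphism at a $3$-cycle depends only on the three relevant points.
We thus get an element $\langle p,q,r \rangle \in \Gamma$ for any three points in distinct sheets,
and only such triples will be considered.
Let $H_a$ be the group generated by these elements.
It contains $a(S)$ and is normalized by $W$.
If $q,r$ lie in two sheets not met by $p_1,p_2,p_3$, then working inside one transversal we see that
\begin{equation} \label{FreshEq}
\langle p_1,p_2,p_3 \rangle \text{ is a word in } \langle p_1,q,r \rangle, \ \langle p_2,q,r \rangle, \ \langle p_3,q,r \rangle.
\end{equation}

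Disjoint triples give commuting elements.
Indeed, by \eqref{FreshEq} we may assume that they have at most one sheet in common.
If they have none, they lie in one transversal.
Otherwise, let $(x,i)$ and $(x',i)$ be their points in the common sheet.
An element of $\Lambda^{I \setminus \{i\}}$ conjugates our two elements into $a_x(S)$ and $a_{x'}(S)$, and \eqref{OrthEq} applies.

List the points of $\Omega_\omega$ so that the sheets recur with period $16$.
Proposition \ref{GlueProp} gives a homomorphism $\Psi \colon \tA(\Omega_\omega) \to H_a$, and we claim that it is onto.
Call a triple good if $\Psi$ takes the $3$-cycle $(p,q,r)$ to $\langle p,q,r \rangle$.
Triples inside an interval of $8$ points are good.
If some good triples lie in one transversal and form a connected hypergraph, then all the triples in their union are good.
Fix $p$, and delete its sheet from the list.
If $q,r,r'$ are consecutive in the remaining list, then $\{q,r,r'\}$ is good,
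so $\{p,q,r\}$ is good if and only if $\{p,r,r'\}$ is.
Starting next to $p$, we find that $\{p,q,r\}$ is good for all consecutive $q,r$.
Given any triple, apply \eqref{FreshEq} with $q,r$ adjacent in the original list.
This proves the claim.

Next we check that $H_a$ is normalized by $\gamma := [\phi:s](c)$, where $c$ is a $3$-cycle with support $J$.
By \eqref{FreshEq}, the group $H_a$ is generated by the triples with at most one point in the sheets of $J$.
Such an element is conjugated into some $a_x(S)$ by an element of $\Lambda^{I \setminus J}$, and the latter group commutes with $\gamma$.
By \eqref{AtomEq}, either $a_x \leq [\phi:s]$ or $a_x \wedge [\phi:s] = 0$, and in both cases $\gamma$ normalizes $a_x(S)$.
Hence $H_a \lhd \Gamma$.

Distinct quasisimple normal subgroups commute, and distinct atoms give distinct solutions.
So the product $N$ of the $H_a$, over all atoms $a \leq o$, is a quotient of a group of the form given in $(1)$.
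It is normal in $\Gamma$ and contains $o(S)$.

\emph{The quotient by $N$.}
In $\Gamma/N$ we have $o = 0$.
Put $b := [y:\Sigma_0]$, and let $E$ be the set of even letters.
The part $b \wedge [x+1:\Sigma_0]$ is a translate of $o$, so it vanishes.
By the rule for parities, translation by $(-1,0)$ interchanges $b \wedge [x:E]$ and $b \wedge \neg[x:E]$.
This translation has odd order, so the two parts are equal.
As they are also disjoint, both vanish, and $b = 0$.
Now translation by $(0,-1)$ interchanges $[y:E]$ and $\neg[y:E]$, so in the same way $\one = 0$.
Thus all the parts are trivial.
Since $\Lambda$ is perfect, $\Alt(I)$ normally generates $W$.
Therefore $\Gamma = N$, which proves $(1)$.

For $(2)$, let $\omega$ be a solution.
Let $W$ act on $\Omega_\omega$ in the natural way,
and let $S^B$ act on the set $\{(x,y)\} \times I$ through the coordinate indexed by the tuple that $\omega$ displays at $(x,y)$.
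Relations (R1)--(R4) hold, and $G$ acts by even permutations since it is generated by perfect groups.
Let $\Gamma$ be the image of $G$ in $\prod_{\omega \in \mathcal{W}} \Alt(\Omega_\omega)$.
Distinct solutions are distinct as functions on $\Z$.
So for each $\omega \in \mathcal{W}$ there is an atom $a$ that acts only on $\{(0,0)\} \times I \subseteq \Omega_\omega$,
and then $H_a$ is the direct factor $\Alt(\Omega_\omega)$.
\end{proof}

\section{Upper bounds on the number of subgroups}

Subgroups of products of alternating groups are counted in \cite{LPS,P2}.
We give a proof that also covers the double covers.
It uses Pyber's theorem \cite{P1} that $\Sym(k)$ has $2^{O(k^2)}$ subgroups.

\begin{prop} \label{CountProp}
Let $P$ be a finite direct product of groups $\tA(\Omega)$, let $n \geq 16$, and let $\gamma \geq 0$.
\begin{enumerate}
\item If for each $d \leq n$ at most $d^{\gamma}$ factors have $|\Omega| = d$, then
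$$\log s_n(P) = O\big(\gamma \log n + (\log n)^2\big).$$
\item If the sets $\Omega$ have distinct sizes, then $\log s_n(P) = O\big((\log n/\log\log n)^2\big)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $H \leq P$ have index at most $n$.
Choosing factors one at a time, we find a product $P_1$ of at most $\log_2 n$ factors with $HP_1 = P$.
Likewise, there is a product $P_2$ of at most $\log_2 n$ other factors such that $HP_2$ contains all the factors outside $P_1$.
If $x,y$ lie in a factor outside $P_1P_2$, then $xp_1,yp_2 \in H$ for some $p_i \in P_i$, so $[x,y] \in H$.
Hence $H$ contains all but $t \leq 2\log_2 n$ of the factors.
Let the exceptional factors be $\tA(\Omega_j)$ for $1 \leq j \leq t$, and note that $d_j := |\Omega_j| \leq n$.
The image $K$ of $H$ in $Y := \prod_j \Sym(\Omega_j)$ has index at most $2^t n \leq n^3$.

Partition $\bigsqcup_j \Omega_j$ into the orbits of the group $K_0$ generated by the $3$-cycles in $K$.
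Then $K_0$ is the product of the alternating groups on the classes.
Let $u_j$ be the number of classes in $\Omega_j$, and set $u := \sum_j u_j$.
We have $u_j \geq 2$, since otherwise $H$ would contain $\tA(\Omega_j)$, as one sees by taking commutators.

We now use Bochert's argument.
Let $R$ be a set of representatives for the classes, and give the points of $R \cap \Omega_j$ weight $\log u_j$.
Among the subsets of $R$ that support no nontrivial element of $K$, let $\Delta$ have maximal weight.
If $\Delta$ had less than half the weight of $R$, then $R \setminus \Delta$ would support an element of $K$ moving some point $p$,
and so would $\Delta \cup \{p\}$.
Their commutator would be a $3$-cycle supported in $R$, which is absurd.
As $k! \geq u_j^k e^{-u_j}$ for all $k$, we get
$$\sum_j \Big(\frac{u_j \log u_j}{2} - u_j\Big) \leq \sum_j \log \big(|\Delta \cap \Omega_j|!\big) \leq \log[Y:K] \leq 3\log n.$$
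Since $t = O(\log n)$, it follows that $\prod_j u_j! = n^{O(1)}$.
The group $K$ preserves our partition.
So once the classes in each $\Omega_j$ are ordered, the $Y$-orbit of the partition has size at most $n^3\prod_j u_j! = n^{O(1)}$.
This size is a product of multinomial coefficients, the $j$-th of which is at least
$d_j!/(d_j-u_j+1)! \geq d_j^{(u_j-1)/2}$. Thus
\begin{equation} \label{ClassEq}
\sum_j u_j \log d_j = O(\log n).
\end{equation}

There are at most $x^2$ sequences of integers greater than $1$ with product at most $x$.
By \eqref{ClassEq}, there are therefore $n^{O(1)}$ choices for the $d_j$, the $u_j$ and the sizes of the classes.
There are then $n^{O(\gamma)}$ choices for the factors, and $n^{O(1)}$ choices for the partition.
The stabilizer of the partition, taken modulo $K_0$, embeds in $C_2 \wr \Sym(u) \leq \Sym(2u)$.
So there are $2^{O(u^2)}$ choices for $K$, and $|\mathrm{Hom}(K,C_2)| \leq 2^{2u}$.
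Finally, the image of $H$ in $\prod_j \tA(\Omega_j)$ is determined by $K$, by its intersection with the centre $C_2^t$,
and by the choice of a complement modulo this intersection.
This leaves at most $2^{t^2+2ut}$ choices. As $t \leq u$, we obtain
\begin{equation}
\log s_n(P) = O\big((1+\gamma)\log n + \max u^2\big).
\end{equation}
By \eqref{ClassEq}, $u = O(\log n)$, which gives $(1)$.
In $(2)$ we may take $\gamma = 0$.
The factors with $d_j \leq (\log n)^{1/3}$ contribute at most $(\log n)^{2/3}$ to $u$,
and by \eqref{ClassEq} the others contribute $O(\log n/\log\log n)$.
\end{proof}

We can now prove Theorem \ref{Res}.
Encoding a computation in a word by means of addition is a standard device of finite model theory (see \cite{Ly}).

\begin{proof}
For each $n$, the number $s_n(G)$ is attained in a finite quotient of $G$,
so Proposition \ref{CountProp} bounds the growth of the groups in Theorem \ref{TechThm}.

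For $(1)$, take $\Sigma = \{0,1\}$, $\Sigma_0 = \{0\}$ and $\mathcal{F} = \emptyset$.
There is one solution of each length $m$ coprime to $6$, so Proposition \ref{CountProp} $(2)$ gives the upper bound.
Given $n$, let $d = 16m^2$ be the largest of the resulting degrees with $d! \leq n$, so that $d \asymp \log n/\log\log n$.
The group $\Alt(d)$ contains $C_2^{d/2}$, whence $s_n(G) \geq 2^{d^2/16}$.

For $(2)$, consider a Turing machine working on a row of $w$ cells.
The first and last cells carry permanent end markers, beyond which the head never moves.
The machine starts at the left end of an otherwise blank row.
It is deterministic, except for a guessing instruction that writes an arbitrary bit without moving the head.

We encode its computations by a system.
A letter records the content of a cell (including the state, if the head is there)
and three flags, called \emph{first}, \emph{special} and \emph{last}.
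The set $\Sigma_0$ consists of the left end markers flagged first.
Conditions on adjacent letters express the following.
\begin{itemize}
\item A letter of $\Sigma_0$ begins an initial row of some length $w$, and exactly the letters of this row are flagged first.
\item The letter following this row is not flagged first, and is the only special letter.
\item The flag last can change only on arrival at a left end marker. At the head, it is set exactly when the state is halting.
\end{itemize}
If $\omega(y)$ is special, so that $y = w$, we impose two more conditions of the form \eqref{SolEq}.
\begin{itemize}
\item $\omega(x+y)$ is flagged first if and only if $\omega(x)$ is flagged last.
\item If $\omega(x)$ is not flagged last, then the content of $\omega(x+y)$ arises from the contents of $\omega(x-1),\omega(x),\omega(x+1)$ by a step of the machine.
\end{itemize}
By induction, the successive blocks of $w$ letters in a solution are the rows of a computation, and the word ends precisely after the halting row.
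So the solutions correspond bijectively to the halting computations with $\tau \geq 2$ rows and $w\tau$ coprime to $6$,
and such a solution has length $w\tau$.

Fix a large integer $a$.
Our machine runs forever unless $w = 6k^a+1$ for a sufficiently large integer $k$.
In that case it computes
$$D_k := w^4 4^k, \quad b_k := k\,g(D_k).$$
This takes time polynomial in $k$, and fits in the row if $a$ is large enough.
By \eqref{RangeEq}, $b_k \leq 2^k$.
Using binary counters, the machine then makes $2^k$ sweeps of the row.
In each of the first $b_k$ sweeps it guesses one bit and erases it.
Finally, it waits until $\tau \equiv 1 \pmod 6$ and halts.
Then $w2^k \leq \tau = O(w2^k)$, and $\tau$ does not depend on the guesses.
For each large $k$ we thus get $2^{b_k}$ solutions, all with $|\Omega_\omega|$ equal to
$$d_k := 16w^2\tau^2, \quad \text{where } D_k \leq d_k \leq D_{k+c}$$
for a constant $c$.

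As $\log d_k \asymp k$ and $g$ is nondecreasing, Proposition \ref{CountProp} $(1)$ applies with $\gamma = O(g(n))$.
In view of \eqref{RangeEq}, it gives $s_n(G) \leq n^{O(g(n))}$.
On the other hand, point stabilizers give $s_{d_k}(G) \geq 2^{k g(D_k)}$.
For infinitely many $k$ we have
$$g(d_k) \leq g(D_{k+c}) \leq 5^c g(D_k),$$
since otherwise $g(D_k)$ would grow at least like $5^k$, contrary to \eqref{RangeEq}.
These values of $k$ give the lower bound.
\end{proof}

\section{Lower bounds on the number of subgroups}

In this section $G$ is a finitely presented group with
\begin{equation} \label{SlowEq}
\log s_n(G) = o(\log n \, \log\log n),
\end{equation}
and we show that its subgroup growth is polynomial.
Condition \eqref{SlowEq} passes to quotients and to subgroups of finite index.
Implied constants may now depend on $G$.
By the Reidemeister--Schreier process, a subgroup of index $\ell$ has a presentation with $O(\ell)$ generators and $O(\ell)$ relators, each of length $O(1)$.

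\begin{lem} \label{BigLem}
Let $c,C \geq 1$.
Assume that a finite quotient $Q$ of $G$ contains $C_p^k$, where $k \geq 1$, and that $\log|Q| \leq ck\log(kp)$.
If $p^k$ is large enough in terms of $G$, $c$ and $C$, then $\log p \geq e^{Ck}$.
\end{lem}

\begin{proof}
Otherwise there is a sequence of examples with $p^k \to \infty$ and $\log p < e^{Ck}$, so that $k \to \infty$.
Counting subspaces, we get
$$\log s_{|Q|}(G) \geq \lfloor k^2/4 \rfloor \log p.$$
If $p \geq k$, then $\log|Q| = O(k\log p)$ and $\log\log|Q| = O(k)$.
If $p < k$, then $\log|Q| = O(k\log k)$.
In both cases $\log|Q| \, \log\log|Q| = O(k^2\log p)$, which contradicts \eqref{SlowEq}.
\end{proof}

\begin{lem} \label{SolLem}
Some finite index subgroup of $G$ has only soluble finite quotients.
\end{lem}

\begin{proof}
We use the following consequence of the classification (see \cite[Chapters 2--3]{GLS}).
Every nonabelian finite simple group $T$ contains a subgroup $C_p^{\rho}$ with $\log|\Aut(T)| = O(\rho\log(\rho p))$,
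such that one of the following holds.
\begin{itemize}
\item $p=2$.
\item $T$ is of Lie type over $\mathbb{F}_{p^e}$,
its group of inner-diagonal automorphisms has index at most $6e$ in $\Aut(T)$ and embeds in $\PGL_r(\Fb_p)$, and $er^2 = O(\rho)$.
\end{itemize}
For classical groups, use the natural module and the centre of the unipotent radical of the stabilizer of a subspace
of about half the dimension (totally singular if there is a form).
For exceptional groups, use the adjoint module and the centre of a long root subgroup.

Let $M = T^{\ell}$ be a nonabelian chief factor of a finite quotient of $G$.
Then $Q := G/C_G(M)$ lies between $M$ and $\Aut(T) \wr \Sym(\ell)$, so Lemma \ref{BigLem} applies with $k = \rho\ell$.
Fix a large $C$, and suppose that $|M|$ is so large that $\log p \geq e^{Ck}$.
Then we are in the second case above.
So a subgroup $H \leq G$ of index at most $6e\ell$ has a homomorphism to $\PGL_r(\Fb_p)$ whose image contains $T$.

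Introduce two $r \times r$ matrices of variables for each generator of $H$, and a scalar variable for each relator.
Impose the equations saying that the two matrices are mutually inverse, and that each relator evaluates to its scalar.
There are $O(e\ell r^2) = O(k)$ variables, the degrees are $O(1)$, and the norms are $r^{O(1)}$.
In Proposition \ref{TransferProp}, with $X=Y$ and $f=1$, we thus have $\log\beta = O(k)$.
If $C$ is large enough, it follows that our homomorphism factors through a quotient of $H$
that embeds in $\PGL_r(\mathbb{C}) \leq \GL_{r^2}(\mathbb{C})$.

A finitely generated complex linear group that is not virtually soluble has growth type at least $n^{\log n/\log\log n}$ \cite{L}.
So this quotient is virtually soluble.
It then has a soluble normal subgroup whose index is at most the Jordan constant of $\GL_{r^2}(\mathbb{C})$ \cite[Chapter 10]{W}.
By Schur's bound for this constant, $\log|T| = O(r^4\log r) = O(k^3)$.
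For large $C$, this contradicts $\log|T| \geq \log p \geq e^{Ck}$.

Hence $|M|$ is bounded, and the intersection of all the subgroups $C_G(M)$ has finite index.
Its image in every finite quotient of $G$ is soluble, as required.
\end{proof}

\begin{lem} \label{DimLem}
Assume that all the finite quotients of $G$ are soluble.
Then the finite-dimensional simple $\Fb_pG$-modules $V$ with $H^1(G,V) \neq 0$ have dimension bounded independently of $p$.
\end{lem}

\begin{proof}
Let $k := \dim V \geq 2$.
Let $M$ be the simple $\mathbb{F}_pG$-module for which $V$ is a summand of $M \otimes \Fb_p$, and set $R := G/C_G(M)$.
Then $H^1(G,M) \neq 0$, whereas $H^1(R,M) = 0$ because $R$ is soluble.
So $G$ maps onto $M \rtimes R$.
By the P\'alfy--Wolf theorem \cite[\S 3]{MW}, $|R| \leq |M|^{9/4}$.
Thus, for any fixed $C$, Lemma \ref{BigLem} gives
\begin{equation} \label{HugeEq}
\log p \geq e^{Ck}
\end{equation}
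once $k$ is large.
We shall construct a module with the same properties and the same dimension, in a characteristic that violates \eqref{HugeEq}.

Write $V = \Ind_H^G V'$, where $V'$ is primitive of dimension $m$ and $[G:H] = \ell = k/m$.
By Suprunenko's description of primitive soluble linear groups \cite[Chapter 3]{W},
the image of $H$ in $\PGL(V')$ has a self-centralizing abelian normal subgroup of order at most $m^2$.
Hence the preimage $E \leq \SL(V')$ of this image has order $t$, with $\log t = O(\log^2 m)$.
By \eqref{HugeEq} we may assume that $p > m$ and $p > t$.
Fix a primitive $t$-th root of unity $\zeta_0 \in \Fb_p$, and let $z \in E$ be the scalar $\zeta_0^{t/m}$.
Each Schreier generator $a$ of $H$ acts on $V'$ as a scalar multiple of some $\varepsilon_a \in E$.
For each relator $w$ of $H$, we have $w(\varepsilon) = z^{j_w}$ with $0 \leq j_w < m$.

Let $Y$ be the scheme in the $O(\ell)$ variables $\zeta,\lambda_a,\lambda_a'$
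defined by the $t$-th cyclotomic polynomial in $\zeta$ and by
\begin{equation}
\lambda_a\lambda_a' = 1, \quad w(\lambda)\,\zeta^{j_w t/m} = 1.
\end{equation}
These equations have degree $O(t)$.
For fixed $\zeta$, the solutions (if any) form a coset of $\mathrm{Hom}(H,\mathbb{G}_m)$.
So $\dim Y \leq b+1$, where $b$ is the torsion-free rank of $H^{\mathrm{ab}}$.
Since $2^b \leq s_{2k}(G)$, we have $b = O(\log^2 k)$.

The Brauer character $\chi$ of $E$ on $V'$ is an ordinary irreducible character, and we write each of its values as a sum of $m$ powers of $\zeta$.
Let $y$ be a point of $Y$ over an algebraically closed field whose characteristic does not divide $t$.
At $y$, the character $\chi$ specializes to that of a simple $E$-module $V'_y$ of dimension $m$, and
$$\theta := \sum_{\varepsilon \in E} \chi(\varepsilon^{-1})\varepsilon$$
specializes to a nonzero multiple of its central idempotent.
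The rule $a \mapsto \lambda_a\varepsilon_a$ makes $V'_y$ an $H$-module, and we set $V_y := \Ind_H^G V'_y$.
By construction, $V = V_{y_1}$ for some $y_1 \in Y(\Fb_p)$.

A word in the generators of $G$ acts on $V_y$ through a monomial $\ell \times \ell$ matrix over $\Z[\lambda,\lambda'][E]$ that does not depend on $y$.
Multiply this matrix by $\theta$, and pass to the regular representation of $E$.
We obtain an $\ell t \times \ell t$ matrix of polynomials.
Its value at $y$ is the action of our word on $V_y^m$, extended by zero on a complement that is the same for all words.

By Burnside's theorem, some $k^2$ words of length less than $k^2$ act on $V$ by linearly independent operators.
Arrange the entries of their polynomial matrices in $k^2$ rows, and let $f$ be $t$ times a maximal minor that does not vanish at $y_1$.
Then $V_y$ is defined and simple wherever $f(y) \neq 0$.
Let $d$ be the number of generators in our presentation of $G$.
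At such a point, $H^1(G,V_y) \neq 0$ if and only if the Fox Jacobian of the presentation has rank less than $(d-1)k$ on $V_y$.
This says that all the minors of size $m(d-1)k$ of the corresponding polynomial matrix vanish.
Let these minors define $X \subseteq Y$.

The degrees of these minors and of $f$, and the logarithms of all the norms, are $(kt)^{O(1)}$.
So in Proposition \ref{TransferProp} we have
\begin{equation}
\log\beta = O\big(\ell(1+\log^2 m)\big) + O\big((b+2)\log(kt)\big) = O(k).
\end{equation}
If $C$ is large enough, then $\log p > \beta$ by \eqref{HugeEq}.
We get a prime $p_0$ with $\log p_0 = O(k)$, and a simple $\Fb_{p_0}G$-module of dimension $k$ with nonzero first cohomology.
For large $k$, this contradicts \eqref{HugeEq} for $p_0$.
\end{proof}

It remains to derive Theorem \ref{SecRes}.
We use three known results.
A finitely generated metabelian group of infinite rank has growth type at least $2^{n^{1/d}}$ for some $d$ \cite{SS}.
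A pro-$p$ group with $\log s_n = o((\log n)^2)$ is $p$-adic analytic, and so has finite rank \cite{Sh}.
A finitely generated group whose profinite completion has finite rank has polynomial subgroup growth \cite{LMS,MS}.

\begin{proof}
Assume \eqref{SlowEq}.
We show that $\widehat{G}$ has finite rank, and for this we are free to pass to subgroups of finite index.
By Lemma \ref{SolLem}, we may assume that every finite quotient $Q$ of $G$ is soluble.
By a theorem of Gasch\"utz, the Fitting subgroup of $Q$ is the intersection of the centralizers of its complemented chief factors $M$.
Each such $M$ has $H^1(G,M) \neq 0$.
The simple summands of $M \otimes \Fb_p$ are Galois conjugate,
so by Lemma \ref{DimLem}, $G/C_G(M)$ is an irreducible soluble linear group of bounded degree.
By Mal'cev's theorem \cite[Chapter 3]{W}, it has an abelian normal subgroup of bounded index.
Passing to a subgroup of finite index once more, we may assume that the closure of $N := [G,G]$ in $\widehat{G}$ is pronilpotent.
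Write this closure as $\prod_p N_p$.
It suffices to bound the ranks of the pro-$p$ groups $N_p$.

By \cite{SS}, the metabelian group $G/[N,N]$ has finite rank, and is therefore minimax \cite[Chapter 5]{LR}.
In particular, the Frattini quotient of $N_p$ is finite.
Its centralizer $K$ in $\widehat{G}/\prod_{q \neq p} N_q$ is open.
It is nilpotent modulo the Frattini subgroup of $N_p$, and hence pronilpotent.
The Sylow pro-$p$ subgroup of $K$ is a quotient of $K$ that contains $N_p$, and it satisfies \eqref{SlowEq}.
By \cite{Sh}, each $N_p$ is $p$-adic analytic.

The factor $\gamma_i(N)/\gamma_{i+1}(N)$ is a quotient of the $i$-th tensor power of $N^{\mathrm{ab}}$.
So it is minimax, and it has a quasicyclic $p$-section only if $N^{\mathrm{ab}}$ has one.
Fix a prime $p$ for which $N^{\mathrm{ab}}$ has none.
Then the dimension of the pro-$p$ completion of $N/\gamma_i(N)$ equals the Hirsch length of $N/\gamma_i(N)$.
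This completion is a quotient of $N_p$,
because each $G/\gamma_i(N)N^{p^j}$ is finitely generated and finite-by-abelian, and hence residually finite.
The Hirsch lengths are therefore at most $\dim N_p$, so some $\gamma_i(N)/\gamma_{i+1}(N)$ is a torsion group.
Being minimax, it involves only finitely many primes.
For every other prime $q$, the group $N_q$ is nilpotent of class less than $i$, so its rank is at most that of $N/\gamma_i(N)$.
The finitely many remaining $N_q$ have finite rank, and the theorem follows.
\end{proof}

\end{document}
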